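\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.2in, right=1.2in, top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks[4]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Semilinear heat equation on groups of Iwasawa type]{Optimal Liouville theorem and universal blow-up estimates for the semilinear heat equation on groups of Iwasawa type}
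\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a Heisenberg, quaternionic Heisenberg or octonionic Heisenberg group of homogeneous dimension $Q$. We prove that $u_t=\Delta_Gu+u^p$ has no positive solution on $G\times\R$ in the whole subcritical range $1<p<\frac{Q+2}{Q-2}$. No condition at infinity is imposed, and the nonlinearity need not be a pure power. We also prove universal pointwise estimates, which show that the blow-up of positive solutions on $G$ is always of type I. The proof combines a Jerison-Lee type identity with a covering argument that replaces the Giga-Kohn monotonicity formula.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group of Iwasawa type, that is, a Heisenberg group, a quaternionic Heisenberg group or the $15$ dimensional octonionic Heisenberg group. Let $Q\geq4$ be its homogeneous dimension. We study positive solutions $u=u(\xi,t)$ of
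\begin{equation}\label{1.1}
u_t=\Delta_Gu+g(u).
\end{equation}
The model case is $g(u)=u^p$. In general, $g\in C^\infty(0,\infty)$ is positive and satisfies, for all $s>0$ and $j\geq2$,
\begin{equation}\label{1.2}
1<p_1\leq\frac{sg'(s)}{g(s)}\leq p_2<\frac{Q+2}{Q-2},\qquad |s^jg^{(j)}(s)|\leq C_j\,g(s),
\end{equation}
with constants $p_1,p_2,C_j$. For example, any finite sum of superlinear subcritical powers with positive coefficients is allowed. Solutions are understood to be smooth.

The interest in entire solutions of (\ref{1.1}) comes from their role as blow-up limits. Their nonexistence leads to estimates for all solutions, with constants independent of the data.

In $\R^n$, the stationary equation with $1<p<\frac{n+2}{n-2}$ has no positive solution by Gidas and Spruck \cite{GS}. The parabolic counterpart was proved for $p<\frac{n(n+2)}{(n-1)^2}$ by Bidaut-V\'eron \cite{BV}, and finally in the full range by Quittner \cite{Q2}; see also \cite{Q1}. For the connection with universal estimates, see Pol\'a\v cik, Quittner and Souplet \cite{PQS}, and for nonlinearities without scale invariance, see \cite{So}. Quittner's proof rests on the Gaussian weighted energy of Giga and Kohn \cite{GK}. This tool is missing on $G$. The generator of the dilations is not horizontal, so the drift in similarity variables is not the horizontal gradient of a weight.

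On groups of Iwasawa type, the stationary problem has been studied through differential identities. Finite energy solutions of the critical equation were classified by Jerison and Lee \cite{JL} on the Heisenberg groups, by Ivanov, Minchev and Vassilev \cite{IMV1,IMV2} on the quaternionic groups, and by Lin \cite{Lin} on the octonionic group. For the Heisenberg groups without the energy condition, see \cite{Li} and the references there. The stationary Liouville theorem for subcritical powers on the Heisenberg groups is due to Ma and Ou \cite{MO}. For its quaternionic version, see the work cited as [LZ] in \cite{Lin}.

Less is known for the parabolic problem. Positive global solutions do not exist when $p\leq1+\frac2Q$, by the Fujita type theorems of Zhang \cite{Zh} and Pascucci \cite{Pa}. We also recall a preprint of J. Wei and K. Wu that carries Bidaut-V\'eron's method to the Heisenberg groups in part of the subcritical range; we quote it from memory and do not use it. To our knowledge, the full subcritical range has been open even on the first Heisenberg group. We settle it on all groups of Iwasawa type.

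\begin{theorem}\label{thm1}
If $g$ satisfies (\ref{1.2}), then (\ref{1.1}) has no positive solution on $G\times\R$. In particular, this holds for $g(u)=u^p$ whenever $1<p<\frac{Q+2}{Q-2}$.
\end{theorem}

Neither endpoint can be included. For $p=1$ there is the solution $e^t$. For $p=\frac{Q+2}{Q-2}$ there are the explicit stationary solutions of Garofalo and Vassilev \cite{GV}.

Theorem \ref{thm1} follows from a local estimate. Here $\cC_r(\zeta)$ is the parabolic cylinder of radius $r$ centered at $\zeta\in G\times\R$; see Section \ref{s2}.

\begin{theorem}\label{thm2}
There is a constant $C$, depending only on $G$ and the constants in (\ref{1.2}), such that every positive solution of (\ref{1.1}) in a cylinder $\cC_r(\zeta)$ satisfies
\begin{equation}\label{1.3}
\frac{g(u(\zeta))}{u(\zeta)}\leq\frac{C}{r^2}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $1<p<\frac{Q+2}{Q-2}$, let $\Omega\subset G$ be open and let $-\infty\leq T_0<T_1\leq\infty$. Every positive solution of $u_t=\Delta_Gu+u^p$ in $\Omega\times(T_0,T_1)$ satisfies
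\begin{equation}\label{1.4}
u(\xi,t)\leq C(G,p)\Big[(t-T_0)^{-\frac1{p-1}}+(T_1-t)^{-\frac1{p-1}}+d(\xi,G\setminus\Omega)^{-\frac2{p-1}}\Big],
\end{equation}
where an infinite quantity raised to a negative power is read as $0$.
\end{corollary}

Thus, for positive solutions on $G$, finite time blow-up is of type I, and global solutions decay uniformly at least like $t^{-1/(p-1)}$.

The proof has two parts. The first is a Jerison-Lee type identity. Its main ingredient is taken from Lin \cite{Lin}: to each direction of the center one attaches a horizontal field $B_\nu$, built from the mixed derivatives of a power of the solution. We find that, with these fields, there is no need to split the horizontal Hessian into components. One short computation then covers all groups of Iwasawa type and all $g$ in (\ref{1.2}). On the Heisenberg groups and for pure powers, identities of this kind are those of \cite{JL,MO}, and we integrate ours following the scheme of \cite{MO}. It rules out bounded steady states.

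The second part turns this rigidity into a lower bound for the dissipation $\iint u_t^2$ near every point where $u$ is large. The use of small dissipation to produce a steady state goes back to Giga \cite{Gi} and is central in \cite{Q1,Q2}. The selection of points is a form of the doubling method of \cite{PQS}. Our additional observation is that a covering argument then bounds $g(u)$ in weak $L^2$ by the $L^2$ norm of $u_t$. The ordinary local energy inequality bounds the dissipation by the lower order quantity $\iint u\,g(u)$. These two estimates close without any monotonicity formula.

\textbf{Convention}: \textit{the indices $i,j$ run over $1,\dots,n$ when they label horizontal directions, and $\nu,\mu$ run over $1,\dots,k$. We write $\nabla$ for the horizontal gradient.}

Section \ref{s2} fixes the notation and recalls some linear theory. Section \ref{s3} contains the identity. In Section \ref{s4} we exclude steady states, estimate the dissipation, and prove the results stated above.

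\section{Notations}\label{s2}

Let $k\geq1$, and let $I_1,\dots,I_k$ be skew-symmetric $n\times n$ matrices with
\begin{equation}\label{2.1}
I_\nu I_\mu+I_\mu I_\nu=-2\delta_{\nu\mu}\Id .
\end{equation}
The associated group of Heisenberg type is $G=\R^n\times\R^k$, with points $\xi=(x,z)$ and product
\[
(x,z)\circ(x',z')=\big(x+x',\,(z^\nu+z'^\nu+\ip{I_\nu x}{x'})_\nu\big).
\]
Its homogeneous dimension is $Q=n+2k$, and its dilations are $\ell\cdot(x,z)=(\ell x,\ell^2z)$. The left-invariant horizontal fields satisfy
\begin{equation}\label{2.2}
X_i=\partial_{x^i}+\sum_\nu(I_\nu x)_i\,\partial_{z^\nu},\qquad
[X_i,X_j]=2\sum_\nu\ip{I_\nu e_i}{e_j}\,\partial_{z^\nu},
\end{equation}
and $\Delta_G=\sum_iX_i^2$.

For $y\in\R^n$, the vectors $y,I_1y,\dots,I_ky$ are orthogonal and have equal length. Let $V_y$ be their span. The group is of \emph{Iwasawa type} if every $V_y$ is invariant under all $I_\nu$. This is the $J^2$ condition of \cite{CDKR}, where it is shown to single out exactly the groups listed in the introduction. We assume it from now on. It will be used only through the next lemma. For $\tau\in\R^k$ put $I_\tau=\sum_\nu\tau_\nu I_\nu$.

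\begin{lemma}\label{lem2.1}
For every symmetric matrix $A$, every $y\in\R^n$ and every $\tau\in\R^k$,
\[
\ip{Ay}{I_\tau y}+\sum_\nu\ip{AI_\nu y}{I_\nu I_\tau y}=0.
\]
\end{lemma}

\begin{proof}
Assume $y\neq0$ and let $y_\varepsilon=y+\varepsilon I_\tau y$. Then $V_{y_\varepsilon}\subset V_y$, and the two spaces have the same dimension. If $\Pi$ is the orthogonal projection onto $V_y$, it follows that
\[
\ip{Ay_\varepsilon}{y_\varepsilon}+\sum_\nu\ip{AI_\nu y_\varepsilon}{I_\nu y_\varepsilon}
=|y_\varepsilon|^2\tr(A\Pi)=(1+\varepsilon^2|\tau|^2)|y|^2\tr(A\Pi).
\]
Differentiate at $\varepsilon=0$.
\end{proof}

Horizontal vector fields are regarded as maps into $\R^n$. For such a field $W$ and a matrix field $T$, we set
\[
(\nabla W)_{ij}=X_jW_i,\qquad \dv W=\sum_iX_iW_i,\qquad(\dv T)_i=\sum_jX_jT_{ij}.
\]
If $T$ is symmetric, then
\begin{equation}\label{2.3}
\dv(TW)=\ip{\dv T}{W}+\tr(T\,\nabla W).
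\end{equation}
Also $(a\otimes b)e=\ip{b}{e}a$, and $|T|$ is the Hilbert-Schmidt norm. The fields $X_i$ preserve Lebesgue measure, so we may integrate by parts with them.

Let $|\xi|=(|x|^4+4|z|^2)^{1/4}$. Then $d(\xi,\xi')=|\xi'^{-1}\circ\xi|$ is a metric \cite{Cy}, and $|\xi|^{2-Q}$ is a multiple of the fundamental solution of $\Delta_G$ \cite{Ka}. We write $\mathbb B_R=\{|\xi|<R\}$. On $G\times\R$ we use the metric
\[
d\big((\xi,t),(\xi',t')\big)=\max\big\{d(\xi,\xi'),|t-t'|^{1/2}\big\}.
\]
Its open balls are the cylinders $\cC_r(\zeta)$, which have measure $cr^{Q+2}$. We abbreviate $\cC_r=\cC_r(0)$.

We need two standard facts from the linear theory. We always extend $g$ by $g(0)=0$.

\begin{lemma}\label{lem2.2}
\emph{(i)} If $v_j$ and $(\partial_t-\Delta_G)v_j$ are uniformly bounded on an open subset of $G\times\R$, then the $v_j$ are locally equicontinuous.

\emph{(ii)} Let $g$ satisfy (\ref{1.2}), and let $v\geq0$, $v\not\equiv0$, be a continuous distributional solution of $-\Delta_Gv=g(v)$ on $G$. Then $v$ is smooth and $v(\xi)\geq c(1+|\xi|)^{2-Q}$ for some $c>0$.
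\end{lemma}

Part (i) follows by representing a cutoff of $v_j$ with the heat kernel, which is locally integrable and smooth away from its pole \cite{F}. In (ii), $v$ is superharmonic. The strong minimum principle and comparison with $|\xi|^{2-Q}$ give the lower bound \cite{BLU}. Smoothness then follows by iterating the Schauder estimates of \cite{F}.

\section{Jerison-Lee type identity}\label{s3}

Throughout this section, $u$ is a smooth positive solution of
\begin{equation}\label{3.1}
-\Delta_Gu=g(u)\quad\text{in }G.
\end{equation}
Put
\[
h=u^{-\frac4{Q-2}},\qquad y=\nabla h,\qquad\tau_\nu=\partial_{z^\nu}h,\qquad w=\frac{|y|^2}{2h}.
\]
Then (\ref{3.1}) becomes
\begin{equation}\label{3.2}
\Delta_Gh=n\lambda+\frac{Q+2}2\,w,\qquad\lambda=\frac{4h}{n(Q-2)}\,\frac{g(u)}u .
\end{equation}
The quantity $\lambda$ is a function of $h$. By (\ref{1.2}),
\begin{equation}\label{3.3}
\delta:=\frac{d\log\lambda}{d\log h}=1-\frac{Q-2}4\Big(\frac{ug'(u)}{g(u)}-1\Big)\in[\delta_0,1),
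\end{equation}
where $\delta_0=1-\frac{Q-2}4(p_2-1)>0$. In particular $\nabla\lambda=\delta\lambda y/h$. We shall never differentiate $\delta$. As in \cite{JL,Lin}, a central role is played by
\[
f=\lambda+\frac w2 .
\]

By (\ref{2.2}), $\nabla y=S+I_\tau$ with $S$ symmetric. Define the symmetric matrices
\[
P=\frac1{2h}\Big(y\otimes y+\sum_\nu I_\nu y\otimes I_\nu y\Big),\qquad
\cD=S-f\,\Id-P,\qquad T=S-(f+w)\Id .
\]
The matrix $P$ is $w$ times the orthogonal projection onto $V_y$. By (\ref{3.2}), $\tr S=nf+(k+1)w$. Since $T=\cD-(w\,\Id-P)$, we obtain, with $m=n-k-1$,
\begin{equation}\label{3.4}
\tr\cD=0,\qquad\tr T=-mw,\qquad|T|^2=|\cD|^2+2\tr(\cD P)+mw^2 .
\end{equation}
Moreover $T$ and $\cD$ agree on $V_y$, and
\begin{equation}\label{3.5}
\nabla y=T+(f+w)\Id+I_\tau .
\end{equation}
Next define the vector fields
\begin{equation}\label{3.6}
\begin{gathered}
N=\frac{fy-I_\tau y}{2h},\qquad D=\frac{\cD y}{2h},\qquad F_\nu=\frac{\cD I_\nu y}{2h},\\
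B_\nu=\nabla\tau_\nu-I_\nu N,\qquad K=\sum_\nu I_\nu B_\nu .
\end{gathered}
\end{equation}
On the octonionic group with critical exponent, $B_\nu$ is the field introduced in \cite{Lin}, up to normalization and a rotation by $I_\nu$. From the definitions,
\begin{equation}\label{3.7}
\ip Ny=fw,\qquad\ip N{I_\nu y}=-w\tau_\nu,\qquad\sum_\nu I_\nu\nabla\tau_\nu=K-kN .
\end{equation}

\begin{lemma}\label{lem3.1}
We have
\begin{gather}
\nabla w=2(N+D),\qquad\nabla f=N+D+\frac{\delta\lambda}hy,\qquad\partial_{z^\nu}w=\frac{\ip{B_\nu}y}h,\label{3.8}\\
\dv T=mN+(Q-1)D+3K+(n-1)\frac{\delta\lambda}hy .\label{3.9}
\end{gather}
\end{lemma}

\begin{proof}
Since $\nabla|y|^2=2(S-I_\tau)y$, we have $h\nabla w=Ty+fy-I_\tau y$. This gives the first two formulas. Also $h\,\partial_{z^\nu}w=\ip{\nabla\tau_\nu}y-w\tau_\nu$, and $\ip{I_\nu N}y=w\tau_\nu$ by (\ref{3.7}). This gives the third.

The commutators in (\ref{2.2}) are central, so $X_jX_jX_i=X_iX_jX_j+2[X_j,X_i]X_j$. Hence
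\[
\dv(\nabla y)=\nabla\Delta_Gh+4\sum_\nu I_\nu\nabla\tau_\nu .
\]
Subtracting $\dv I_\tau=\sum_\nu I_\nu\nabla\tau_\nu$ and using (\ref{3.7}), we find
\[
\dv T=\nabla\Delta_Gh+3(K-kN)-\nabla f-\nabla w .
\]
By (\ref{3.2}), $\nabla\Delta_Gh=n\nabla\lambda+(Q+2)(N+D)$. Since $Q-1-3k=m$, (\ref{3.9}) follows.
\end{proof}

We use the weighted divergence
\[
\cL Z=2h^{1+\frac Q2}\dv\big(h^{-\frac Q2}Z\big)=2h\dv Z-Q\ip Zy .
\]
Note that
\begin{equation}\label{3.10}
\cL Z=\dv(2hZ)-(Q+2)\ip Zy .
\end{equation}

\begin{lemma}\label{lem3.2}
For each $\nu$,
\begin{equation}\label{3.11}
\cL B_\nu=2n\delta\lambda\tau_\nu+\ip{K-D}{I_\nu y}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating (\ref{3.2}) in $z^\nu$ and using (\ref{3.8}), we get
\begin{equation}\label{3.12}
2h\,\Delta_G\tau_\nu=2n\delta\lambda\tau_\nu+(Q+2)\ip{B_\nu}y .
\end{equation}
From the definition of $N$,
\[
2h\dv(I_\nu N)=-2\ip{I_\nu N}y+\ip{\nabla f}{I_\nu y}-\sum_\mu\ip{\nabla\tau_\mu}{I_\nu I_\mu y}+\tr\big(I_\nu(f\,\Id-I_\tau)\nabla y\big).
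\]
The first term equals $-2w\tau_\nu$. By (\ref{3.7}) and (\ref{3.8}), the second equals $-w\tau_\nu+\ip D{I_\nu y}$. By (\ref{2.1}) and (\ref{3.7}), the third equals
\[
-\ip{K-kN}{I_\nu y}+2\ip{\nabla\tau_\nu}y=(2-k)w\tau_\nu-\ip K{I_\nu y}+2\ip{B_\nu}y .
\]
For the fourth, write $\nabla y=(f\,\Id+I_\tau)+(T+w\,\Id)$. The product $(f\,\Id-I_\tau)(f\,\Id+I_\tau)$ is a multiple of $\Id$, so the first summand contributes nothing. The second summand is symmetric with trace $(k+1)w$, and the symmetric part of $I_\nu(f\,\Id-I_\tau)$ is $\tau_\nu\Id$. So the fourth term equals $(k+1)w\tau_\nu$.

The multiples of $w\tau_\nu$ cancel, and
\[
2h\dv(I_\nu N)=\ip{D-K}{I_\nu y}+2\ip{B_\nu}y .
\]
Subtract this and $Q\ip{B_\nu}y$ from (\ref{3.12}).
\end{proof}

The identity is a combination of the following three divergences.

\begin{proposition}\label{prop3.3}
\begin{align*}
O_1:=\cL(fD)={}&f|\cD|^2+2h|D|^2+2\delta\lambda\big[(n-1)fw+\ip Dy\big]\\
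&+2f\tr(\cD P)-2f\ip Dy-\ip D{I_\tau y}+3f\ip Ky .
\end{align*}
\end{proposition}

\begin{proof}
We have $2hD=Ty$. By (\ref{2.3}), (\ref{3.5}) and (\ref{3.9}),
\[
\dv(Ty)=mfw+\ip{(Q-1)D+3K}y+2(n-1)\delta\lambda w+|T|^2+(f+w)\tr T .
\]
By (\ref{3.4}), $mfw+|T|^2+(f+w)\tr T=|\cD|^2+2\tr(\cD P)$. By (\ref{3.8}),
\[
2h\ip{\nabla f}D=2h|D|^2+f\ip Dy-\ip D{I_\tau y}+2\delta\lambda\ip Dy .
\]
Insert these into $O_1=f\dv(Ty)+2h\ip{\nabla f}D-(Q+2)f\ip Dy$, which is (\ref{3.10}).
\end{proof}

\begin{proposition}\label{prop3.4}
\begin{align*}
O_2:=\cL\Big(\sum_\nu\tau_\nu F_\nu\Big)={}&2h\sum_\nu\ip{F_\nu}{B_\nu}\\
&+f\tr(\cD P)-f\ip Dy-2\ip D{I_\tau y}+3\ip K{I_\tau y}.
\end{align*}
\end{proposition}

\begin{proof}
We have $2h\sum_\nu\tau_\nu F_\nu=TI_\tau y$ and $\sum_\nu\tau_\nu\ip{F_\nu}y=\ip D{I_\tau y}$. Thus (\ref{3.10}) and (\ref{2.3}) give
\[
O_2=\ip{\dv T}{I_\tau y}+\tr(TI_\tau\nabla y)+\sum_\nu\ip{\cD I_\nu y}{\nabla\tau_\nu}-(Q+2)\ip D{I_\tau y}.
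\]
By (\ref{3.9}) and (\ref{3.7}), the first term is $-mw|\tau|^2+\ip{(Q-1)D+3K}{I_\tau y}$. Since $I_\tau$ is skew-symmetric, (\ref{3.5}) shows that the second term is $\tr(TI_\tau^2)=mw|\tau|^2$. In the third term put $\nabla\tau_\nu=B_\nu+I_\nu N$. By Lemma \ref{lem2.1},
\begin{align*}
\sum_\nu\ip{\cD I_\nu y}{I_\nu N}
&=\frac f{2h}\sum_\nu\ip{\cD I_\nu y}{I_\nu y}-\frac1{2h}\sum_\nu\ip{\cD I_\nu y}{I_\nu I_\tau y}\\
&=f\tr(\cD P)-f\ip Dy+\ip D{I_\tau y}.
\end{align*}
Adding the terms gives the formula.
\end{proof}

\begin{proposition}\label{prop3.5}
\begin{align*}
O_3:=\cL\Big(\sum_\nu\tau_\nu B_\nu\Big)={}&2h\sum_\nu|B_\nu|^2+2n\delta\lambda|\tau|^2\\
&-\ip D{I_\tau y}-f\ip Ky+2\ip K{I_\tau y}.
\end{align*}
\end{proposition}

\begin{proof}
We have $O_3=\sum_\nu\tau_\nu\cL B_\nu+2h\sum_\nu\ip{B_\nu+I_\nu N}{B_\nu}$. Now use Lemma \ref{lem3.2} and
\[
2h\sum_\nu\ip{I_\nu N}{B_\nu}=-2h\ip NK=-f\ip Ky+\ip K{I_\tau y}.\qedhere
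\]
\end{proof}

\begin{theorem}[Jerison-Lee type identity]\label{thmJL}
Let
\[
Z=fD+\sum_\nu\tau_\nu(3B_\nu-2F_\nu),\qquad\cM=f|\cD|^2+h\sum_\nu|B_\nu|^2+\lambda^2w .
\]
Then
\begin{equation}\label{3.13}
\begin{aligned}
\cL Z={}&f|\cD|^2+2h|D|^2+h\sum_\nu\big(6|B_\nu|^2-4\ip{F_\nu}{B_\nu}\big)\\
&+2\delta\lambda\big[(n-1)fw+\ip Dy+3n|\tau|^2\big].
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{3.14}
\cL Z\geq\min\{\tfrac15,\delta_0\}\,\cM,\qquad|Z|\leq C(f+|\tau|)\sqrt{\cM/h}.
\end{equation}
\end{theorem}

\begin{proof}
We have $\cL Z=O_1-2O_2+3O_3$. In this combination, the second lines of the three propositions cancel. This proves (\ref{3.13}).

The vectors $y,I_\nu y$ are orthogonal with squared length $2hw$, and $w\leq2f$. Therefore
\begin{equation}\label{3.15}
|D|^2+\sum_\nu|F_\nu|^2\leq\frac{w}{2h}|\cD|^2\leq\frac fh|\cD|^2 .
\end{equation}
This gives the bound on $|Z|$. It also gives
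\[
4h\sum_\nu|\ip{F_\nu}{B_\nu}|\leq5h\sum_\nu|B_\nu|^2+\frac45f|\cD|^2 .
\]
Since $\delta<1$ and $\lambda\leq f$,
\[
2\delta\lambda|\ip Dy|\leq2h|D|^2+\delta^2\lambda^2w\leq2h|D|^2+\delta\lambda fw .
\]
Hence $\cL Z\geq\frac15f|\cD|^2+h\sum_\nu|B_\nu|^2+(2n-3)\delta\lambda fw$. As $n\geq2$, (\ref{3.14}) follows.
\end{proof}

Three first order formulas will be needed to control the cutoff terms.

\begin{lemma}\label{lem3.7}
We have
\begin{align}
h^{\frac Q2}\dv\big(h^{-\frac Q2}wy\big)&=(n+2)\lambda w-\frac{Q-4}2w^2+2\ip Dy,\label{3.16}\\
h^{\frac Q2}\dv\big(h^{-\frac Q2}I_\tau y\big)&=kfw-\ip Ky-n|\tau|^2,\label{3.17}\\
h^{\frac Q2}\dv\big(h^{-\frac Q2-1}\lambda^2y\big)&=\frac{\lambda^2}h\Big[n\lambda+\Big(4\delta-\frac{Q+2}2\Big)w\Big].\label{3.18}
\end{align}
\end{lemma}

\begin{proof}
The left side of (\ref{3.16}) is $w\Delta_Gh+2\ip{N+D}y-Qw^2$. The left side of (\ref{3.17}) is $\sum_\nu\ip{\nabla\tau_\nu}{I_\nu y}+\tr I_\tau^2$. The left side of (\ref{3.18}) is $\lambda^2h^{-1}\big[\Delta_Gh+(4\delta-Q-2)w\big]$. Now apply (\ref{3.2}) and (\ref{3.7}).
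\end{proof}

\section{Proof of the main results}\label{s4}

\subsection{Steady states}

\begin{proposition}\label{prop4.1}
If $g$ satisfies (\ref{1.2}), then (\ref{3.1}) has no bounded positive solution.
\end{proposition}

\begin{proof}
Suppose that $u$ is such a solution. In this proof, constants may depend on $u$ but not on $R$. Set
\[
V=\frac{g(u)}u,\qquad\theta=\frac{2(Q-4)}{Q-2}\geq0,\qquad s=7+\frac{2\theta}{p_2-1},\qquad d\sigma=h^{-\frac Q2}d\xi .
\]
For $R\geq2$, take $\eta\in C_c^\infty(\mathbb B_{2R})$ with $0\leq\eta\leq1$, $\eta=1$ on $\mathbb B_R$ and $|\nabla\eta|\leq C/R$. Define
\[
\cI=\int\eta^s\,\frac{\cM}h\,d\sigma,\qquad
\cJ=\int\big(\eta^{s-2}\lambda^2+R^{-4}\eta^{s-6}h^2\big)\,d\sigma .
\]
Multiply the first inequality of (\ref{3.14}) by $\eta^s/h$ and integrate by parts. The second inequality of (\ref{3.14}) and the Cauchy-Schwarz inequality give
\begin{equation}\label{4.1}
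\cI\leq CR^{-2}\int\eta^{s-2}\big(f^2+|\tau|^2\big)\,d\sigma .
\end{equation}

We first estimate the contribution of $w$. Since $u$ is bounded, Lemma \ref{lem2.2}(ii) gives $c\leq h\leq CR^4$ on $\mathbb B_{2R}$. Hence
\[
\psi=1+\log\frac{\sup_{\mathbb B_{2R}}h}{h}
\]
satisfies $1\leq\psi\leq\Lambda:=C\log R$ there, and $\ip{\nabla\psi}y=-2w$. (This weight is really needed only when $Q=4$.) Test (\ref{3.16}) with $\psi\eta^{s-2}$. Using $Q\geq4$ and $|\ip Dy|\leq w|\cD|$, we get
\[
\int\eta^{s-2}w^2\,d\sigma\leq C\Lambda\int\Big[\eta^{s-2}\big(\lambda w+w|\cD|\big)+R^{-1}\eta^{s-3}h^{\frac12}w^{\frac32}\Big]d\sigma .
\]
Since $w\leq2f$, for every $\varepsilon>0$ we have
\[
C\Lambda\eta^{s-2}w|\cD|\leq\varepsilon R^2\eta^s\frac{f|\cD|^2}h+C_\varepsilon\Lambda^2R^{-2}\eta^{s-4}hw .
\]
By Young's inequality, the last term here and the two other terms above are each at most
\[
\tfrac16\eta^{s-2}w^2+C_\varepsilon\Lambda^4\big(\eta^{s-2}\lambda^2+R^{-4}\eta^{s-6}h^2\big).
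\]
After renaming $\varepsilon$, we obtain
\begin{equation}\label{4.2}
\int\eta^{s-2}w^2\,d\sigma\leq\varepsilon R^2\cI+C_\varepsilon\Lambda^4\cJ .
\end{equation}

Next, test (\ref{3.17}) with $\eta^{s-2}$:
\[
n\int\eta^{s-2}|\tau|^2d\sigma\leq C\int\Big[\eta^{s-2}\big(fw+|K|\sqrt{hw}\big)+R^{-1}\eta^{s-3}|\tau|\sqrt{hw}\Big]d\sigma .
\]
We have $|K|^2\leq k\cM/h$ and $R^{-2}\eta^{s-4}hw\leq\eta^{s-2}w^2+R^{-4}\eta^{s-6}h^2$. So for every $\varepsilon'>0$,
\begin{equation}\label{4.3}
\int\eta^{s-2}|\tau|^2d\sigma\leq\varepsilon'R^2\cI+C_{\varepsilon'}\Big(\int\eta^{s-2}w^2d\sigma+\cJ\Big).
\end{equation}
Insert (\ref{4.2}) and (\ref{4.3}) into (\ref{4.1}), choosing first $\varepsilon'$ and then $\varepsilon$ small. This gives $\cI\leq C\Lambda^4R^{-2}\cJ$.

Testing (\ref{3.18}) with $\eta^s$ now yields
\[
\int\eta^s\frac{\lambda^3}h\,d\sigma\leq C\int\eta^s\frac{\lambda^2w}h\,d\sigma+CR^{-2}\int\eta^{s-2}\lambda^2d\sigma\leq C\Lambda^4R^{-2}\cJ .
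\]
Since $\lambda$ is a constant multiple of $hV$ and $h^{2-Q/2}=u^\theta$, this reads
\begin{equation}\label{4.4}
\int\eta^su^\theta V^3d\xi\leq C\Lambda^4\int\big(R^{-2}\eta^{s-2}V^2+R^{-6}\eta^{s-6}\big)u^\theta\,d\xi .
\end{equation}

Fix a large constant $A$. The part of the right side coming from $\{\eta^2V\geq A\Lambda^4R^{-2}\}$ is at most half of the left side. On the complementary set, we use $V\geq cu^{p_2-1}$, which holds by (\ref{1.2}) because $u$ is bounded. It gives
\[
\eta^{s-6}u^\theta\leq C(\Lambda^4R^{-2})^{\frac\theta{p_2-1}},
\]
and the integrand there, including the factor $C\Lambda^4$, is at most $C\Lambda^{12}R^{-6}\eta^{s-6}u^\theta$. Finally, $\frac{2\theta}{p_2-1}\geq Q-4$. Therefore
\[
\int_{\mathbb B_R}u^\theta V^3d\xi\leq C(\log R)^CR^{Q-6-\frac{2\theta}{p_2-1}}\leq C(\log R)^CR^{-2}.
\]
Letting $R\to\infty$ contradicts $u>0$.
\end{proof}

\subsection{Dissipation}
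From now on, constants depend only on $G$ and the constants in (\ref{1.2}). For $M>0$ put
\[
\ell_g(M)=\Big(\frac M{g(M)}\Big)^{\frac12},\qquad
E_g(M)=g(M)^2\ell_g(M)^{Q+2}=M^{\frac{Q+2}2}g(M)^{-\frac{Q-2}2}.
\]
By (\ref{1.2}), for $b\geq1$,
\begin{equation}\label{4.5}
\ell_g(bM)^2\leq b^{-(p_1-1)}\ell_g(M)^2,\qquad E_g(bM)\geq b^{2\delta_0}E_g(M).
\end{equation}
In particular, $\ell_g$ is a decreasing bijection of $(0,\infty)$.

If $u$ solves (\ref{1.1}) and $\ell=\ell_g(M)$, then
\begin{equation}\label{4.6}
v(\xi,t)=M^{-1}u\big(\xi_0\circ(\ell\cdot\xi),\,t_0+\ell^2t\big)
\end{equation}
solves (\ref{1.1}) with nonlinearity $g(Ms)/g(M)$. This nonlinearity satisfies (\ref{1.2}) with the same constants and equals $1$ at $s=1$. On corresponding sets,
\begin{equation}\label{4.7}
\iint u_t^2=E_g(M)\iint v_t^2 .
\end{equation}

\begin{lemma}\label{lem4.2}
There are $L\geq1$ and $\varepsilon_0>0$ with the following property. If $u$ is a positive solution of (\ref{1.1}) near the closure of $\cC_{L\ell_g(M)}(\zeta)$ and $u(\zeta)\geq M$, then
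\[
\iint_{\cC_{L\ell_g(M)}(\zeta)}u_t^2\geq\varepsilon_0E_g(M).
\]
\end{lemma}

\begin{proof}
By (\ref{4.6}) and (\ref{4.7}), we may assume $\zeta=0$, $M=1$ and $g(1)=1$. If the lemma fails, there are nonlinearities $g_j$ with $g_j(1)=1$, and solutions $u_j$ near $\overline{\cC_j}$, such that
\[
u_j(0)\geq1,\qquad\iint_{\cC_j}(\partial_tu_j)^2<\frac1j .
\]
Let $\zeta_j$ maximize
\[
\zeta\longmapsto\frac{j-d(\zeta,0)}{\ell_{g_j}(u_j(\zeta))}
\]
on $\overline{\cC_j}$. Put $M_j=u_j(\zeta_j)$, $\ell_j=\ell_{g_j}(M_j)$ and $r_j=j-d(\zeta_j,0)$. Comparison with $\zeta=0$ gives $r_j/\ell_j\geq j$. Since $r_j\leq j$, it follows that $\ell_j\leq1$. Hence $M_j\geq1$, and $E_{g_j}(M_j)\geq1$ by (\ref{4.5}).

On $\cC_{r_j/2}(\zeta_j)\subset\cC_j$, maximality gives $\ell_{g_j}(u_j)\geq\ell_j/2$. By (\ref{4.5}), $u_j\leq4^{1/(p_1-1)}M_j$ there. Rescale by (\ref{4.6}) at the point $\zeta_j$ with $M=M_j$. We obtain solutions $v_j$ on $\cC_{j/2}$, with nonlinearities $\tilde g_j$, such that
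\[
v_j(0)=1,\qquad0<v_j\leq4^{\frac1{p_1-1}},\qquad\iint_{\cC_{j/2}}(\partial_tv_j)^2<\frac1j .
\]
By (\ref{1.2}) and $\tilde g_j(1)=1$, a subsequence of $\tilde g_j$ converges in $C^\infty_{loc}(0,\infty)$ to a function $g_\infty$ satisfying (\ref{1.2}). The convergence is uniform on bounded subsets of $[0,\infty)$, because $\tilde g_j(s)\leq s^{p_1}$ for $s\leq1$.

By Lemma \ref{lem2.2}(i), a further subsequence of $v_j$ converges locally uniformly to a bounded function $v\geq0$ with $v(0)=1$. In the sense of distributions, $v_t=0$ and $-\Delta_Gv=g_\infty(v)$. By Lemma \ref{lem2.2}(ii), $v$ is smooth and positive. This contradicts Proposition \ref{prop4.1}.
\end{proof}

\subsection{Integral estimates}
In this subsection, $g(1)=1$ and $u$ is a positive solution of (\ref{1.1}) in $\cC_3$. For $1\leq r\leq2$ define the finite quantities
\[
\Phi(r)=\iint_{\cC_r}u_t^2,\qquad H(r)=\iint_{\cC_r}\big(1+u\,g(u)\big).
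\]

\begin{lemma}\label{lem4.3}
For $1\leq r<r'\leq2$, we have $\Phi(r)\leq C(r'-r)^{-4}H(r')$.
\end{lemma}

\begin{proof}
Let $\Gamma(u)=\int_0^ug$. Then $\Gamma(u)\leq u\,g(u)$ and $u^2\leq1+u\,g(u)$. Let $\varphi$ be smooth with compact support in $\cC_2$. Multiplying (\ref{1.1}) by $\varphi^2u$ and by $\varphi^2u_t$ gives, respectively,
\begin{align*}
\iint\varphi^2|\nabla u|^2&=\iint\Big[\varphi^2u\,g(u)+\varphi\varphi_tu^2-2\varphi u\ip{\nabla\varphi}{\nabla u}\Big],\\
\iint\varphi^2u_t^2&=\iint\Big[\varphi\varphi_t\big(|\nabla u|^2-2\Gamma(u)\big)-2\varphi u_t\ip{\nabla\varphi}{\nabla u}\Big].
\end{align*}
Put $e=r'-r$ and $r''=r+e/2$. We use cutoffs with $0\leq\varphi\leq1$ and $|\nabla\varphi|+|\varphi_t|\leq C/e$. With a cutoff between $\cC_{r''}$ and $\cC_{r'}$, the first identity gives
\[
\iint_{\cC_{r''}}|\nabla u|^2\leq Ce^{-2}H(r').
\]
With a cutoff between $\cC_r$ and $\cC_{r''}$, the second gives
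\[
\Phi(r)\leq Ce^{-2}\iint_{\cC_{r''}}\big(|\nabla u|^2+\Gamma(u)\big).
\]
The lemma follows.
\end{proof}

The next lemma goes in the opposite direction, and it comes with a small coefficient.

\begin{lemma}\label{lem4.4}
Let $a=2+\frac4{p_1-1}$. For $1\leq r<r'\leq2$ and $0<\ell\leq(r'-r)/L$,
\begin{equation}\label{4.8}
H(r)\leq C\ell^2\,\Phi(r')+C\ell^{-a}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\ell_g(M)\leq\ell$, and put $\rho=L\ell_g(M)$. In $\{u>M\}\cap\cC_r$, choose a maximal family of points with mutual distances at least $2\rho$. The cylinders of radius $\rho$ around these points are disjoint and lie in $\cC_{r'}$. By Lemma \ref{lem4.2}, their number is at most $\Phi(r')/(\varepsilon_0E_g(M))$. The cylinders of radius $2\rho$ cover $\{u>M\}\cap\cC_r$. Therefore
\begin{equation}\label{4.9}
\big|\{u>M\}\cap\cC_r\big|\leq C\,\frac{\ell_g(M)^{Q+2}}{E_g(M)}\,\Phi(r')=\frac{C\,\Phi(r')}{g(M)^2}.
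\end{equation}

Now define $M_0$ by $\ell_g(M_0)=\ell$, and put $M_j=2^jM_0$. On $\{M_j<u\leq M_{j+1}\}$ we have $u\,g(u)\leq2^{1+p_2}M_jg(M_j)$. By (\ref{4.9}) and (\ref{4.5}),
\[
\iint_{\cC_r\cap\{u>M_0\}}u\,g(u)\leq C\Phi(r')\sum_{j\geq0}\frac{M_j}{g(M_j)}=C\Phi(r')\sum_{j\geq0}\ell_g(M_j)^2\leq C\ell^2\Phi(r').
\]
Since $\ell\leq1$ and $g(1)=1$, we have $1\leq M_0\leq\ell^{-2/(p_1-1)}$. On $\{u\leq M_0\}$, therefore, $u\,g(u)\leq M_0^2\ell^{-2}\leq\ell^{-a}$. Adding the two parts proves (\ref{4.8}).
\end{proof}

\begin{proposition}\label{prop4.5}
We have $\Phi(1)\leq C$.
\end{proposition}

\begin{proof}
Let $1\leq r<r'\leq2$ and $e=r'-r$. Apply Lemma \ref{lem4.4} between $r$ and $r+e/2$, and Lemma \ref{lem4.3} between $r+e/2$ and $r'$. For $0<\ell\leq e/(2L)$ this gives
\[
H(r)\leq C\ell^2e^{-4}H(r')+C\ell^{-a}.
\]
Taking $\ell=ce^2$ with $c$ small, we get
\begin{equation}\label{4.10}
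H(r)\leq\tfrac12H(r')+C(r'-r)^{-2a}.
\end{equation}
Choose $\vartheta\in(0,1)$ with $\vartheta^{2a}=\frac34$, and put $r_j=2-\frac12\vartheta^j$. Iterating (\ref{4.10}) along $r_0<r_1<\cdots$ gives
\[
H(\tfrac32)\leq2^{-J}H(2)+C\sum_{j=0}^{J-1}\big(\tfrac23\big)^j .
\]
Since $H(2)<\infty$, we may let $J\to\infty$ and obtain $H(\frac32)\leq C$. Lemma \ref{lem4.3} then bounds $\Phi(1)$.
\end{proof}

\subsection{The conclusion}

\begin{proof}[Proof of Theorem \ref{thm2}]
First suppose that $g(1)=1$ and that $u$ is a solution in $\cC_3$. Put $M=u(0)$, and assume $M\geq1$. If $L\ell_g(M)>1$, then $M\leq L^{2/(p_1-1)}$ by (\ref{4.5}). Otherwise, (\ref{4.5}), Lemma \ref{lem4.2} and Proposition \ref{prop4.5} give
\[
\varepsilon_0M^{2\delta_0}\leq\varepsilon_0E_g(M)\leq\Phi(1)\leq C .
\]
In all cases $u(0)\leq C_0$, with a constant $C_0\geq1$ independent of $u$.

For a general $g$ and a solution in $\cC_r(\zeta)$, choose $M$ with $\ell_g(M)=r/3$ and rescale by (\ref{4.6}). The previous case gives $u(\zeta)\leq C_0M$. By (\ref{1.2}),
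\[
\frac{g(u(\zeta))}{u(\zeta)}\leq C_0^{\,p_2-1}\,\frac{g(M)}M=\frac{9C_0^{\,p_2-1}}{r^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor}]
A positive solution on $G\times\R$ would satisfy (\ref{1.3}) for every $r$, which is impossible. For the corollary, apply (\ref{1.3}) with
\[
r=\min\big\{d(\xi,G\setminus\Omega),\,(t-T_0)^{1/2},\,(T_1-t)^{1/2}\big\}.\qedhere
\]
\end{proof}

\begin{remark}
After Proposition \ref{prop4.1}, we used only translations, dilations, cutoff functions, a homogeneous left-invariant metric and Lemma \ref{lem2.2}. All of these are available on any Carnot group with $Q\geq3$; for a smooth subadditive homogeneous norm, see \cite{HS}. So on such a group, for $g(u)=u^p$ with $1<p<\frac{Q+2}{Q-2}$, Theorems \ref{thm1} and \ref{thm2} hold if and only if $-\Delta_Gu=u^p$ has no bounded positive solution. In $\R^n$, $n\geq3$, this gives a short derivation of Quittner's theorem \cite{Q2} from that of Gidas and Spruck \cite{GS}. We make no claim about the stationary problem on other groups, where Lemma \ref{lem2.1} is not available.
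\end{remark}

\end{document}
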